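\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pol}{\mathsf P}
\newcommand{\tX}{\widetilde X}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{From Kingman to Bolthausen--Sznitman: genealogies in mutation selection equilibria with moving optimum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An asexual population that follows a moving optimum descends from a few unusually fit individuals. We determine the resulting genealogy in an individual based model with Brownian mutations, convex selection and logistic competition, started from equilibrium. The size $\sigma$ of mutations tends to zero and the carrying capacity grows like $e^{a/\sigma}$. There are two explicit thresholds $a_1<a_2$. Above $a_2$, the genealogy converges to Kingman's coalescent. Between $a_1$ and $a_2$, it converges to a Beta$(2-\alpha,\alpha)$ coalescent, and every $\alpha\in(1,2)$ occurs, although the deterministic model still predicts the population size correctly. Below $a_1$, the population carries an additional load and the limit is a delayed Bolthausen--Sznitman coalescent. In each case we identify the time scale, including its constant. The proof relies on neutral fractions and on a nonlinear substitute for the dual eigenfunction.
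\end{abstract}
\maketitle

\section{Introduction}

\subsection{Model description}
When the environment changes steadily, a population survives by following the optimal phenotype at some distance. Forien, Garnier and Patout \cite{FGP} showed that, in an infinite asexual population, a lineage traced back in time leaves the bulk of the trait distribution and settles near the optimum, where individuals are rare. Genetic diversity depends on how several such lineages merge, which a deterministic model cannot describe. It is conjectured in \cite{FGP} that they merge according to Kingman's coalescent.

The asymptotic regime studied in \cite{FGP} is that of small mutations. Optimal individuals are then exponentially rare, and it matters how large the population is. Hall, Forien, Osmond and Calvez \cite{HFOC} recently found, by simulations and formal asymptotics, that a finite population can lose the optimal trait altogether. They leave the analysis of the individual based model as an open question. In this work we describe the genealogy on both sides of this transition. We also find a second transition, which has no effect on the limiting population size.

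Each individual carries a trait in $\R$, which evolves as a Brownian motion with variance $\sigma^2$ per unit time. This is the diffusive model of \cite[Section 4]{FGP} and \cite{CHMT}. The optimum moves at speed $\sigma c$, with $c>0$, and $z$ denotes the trait in the moving frame. An individual gives birth at rate $\beta$ to a child with the same trait, and dies at rate
\[
\mu(z)+N_t/N .
\]
Here $N_t$ is the number of individuals and $N$ is the carrying capacity. We assume that $\mu\geq0$ is $\mathcal C^2$ and strictly convex, grows at most polynomially, and satisfies $\mu(0)=0$. We also assume that
\[
\lambda:=\beta-c^2/2>0 .
\]
The parameters $\beta,c,\mu$ are fixed, while
\begin{equation}\label{regime}
\sigma\to0,\qquad \sigma\log N\to a\in(0,\infty).
\end{equation}

We mostly use the variable $y=z/\sigma$, in which traits are standard Brownian motions with drift $-c$. The population is the point measure $X_t=\sum_i\delta_{y_i(t)}$. Without competition, its mean would be governed by
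\[
\cL g=\tfrac12g''-cg'+\big(\beta-\mu(\sigma y)\big)g .
\]
Let $v_0>0$ be the ground state of $-\frac12\partial_y^2+\mu(\sigma y)$. Its energy, which we write $\lambda-\lambda_\sigma$, is positive and tends to $0$. The dual eigenfunction of \cite{FGP} is $e^{cy}v_0$, with eigenvalue $\lambda_\sigma$. The deterministic mutation selection equilibrium, counted in individuals, is
\[
F^\infty=\lambda_\sigma N\,\frac{e^{-cy}v_0}{\int e^{-cy}v_0}.
\]

\subsection{Mathematical results}
The profile $F^\infty$ cannot describe a population that has lost the optimum. We replace the dual eigenfunction by the bounded positive solution of
\begin{equation}\label{eq u}
\cL u-\kappa u=\beta u^2,\qquad 0<\kappa<\lambda_\sigma .
\end{equation}
This is the equation for the survival probability of a family when the death rate due to competition is frozen at $\kappa$. Set
\begin{equation}\label{def pi}
v=e^{-cy}u,\qquad \pi=\frac{v^2}{\int v^2},\qquad F=\frac\pi u,\qquad m=\int F .
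\end{equation}

Define $z_{\min}<0<z_2<z_3$ by $\mu(z_{\min})=\lambda$, $\sqrt{2\mu(z_2)}=c/3$ and $\sqrt{2\mu(z_3)}=c$. For $x\in[z_{\min},z_3]$, let $z^*(x)<0$ solve $\mu(z^*(x))=\mu(x\wedge0)+c^2/2$, and put
\begin{equation}\label{def a}
\fa(x)=\int_{z^*(x)}^x\Big(c-\sqrt{2\big(\mu(z)-\mu(x\wedge0)\big)}\Big)dz .
\end{equation}
We set $a_0=\fa(z_{\min})$, $a_1=\fa(0)$ and $a_2=\fa(z_2)$.

\begin{prop}[Tuned equilibrium]\label{prop eq}
The function $\fa$ is continuous and strictly increasing. If $a>a_0$ and $\sigma$ is small, there is a largest $\kappa\in(0,\lambda_\sigma)$ such that $m=\kappa N$. It converges to $\lambda-\mu(z_0)$, where
\[
z_f=\fa^{-1}\big(a\wedge\fa(z_3)\big),\qquad z_0=z_f\wedge0 .
\]
\end{prop}

We use this value of $\kappa$, and call $F$ the \emph{tuned equilibrium}. Its dominant trait is $z^*=z^*(z_f)$. When $z_f<z_3$, the \emph{front} $z_f$ is the trait at which $u$ becomes of order one. We distinguish three regimes, each with an exponent $\alpha$:
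\[
\begin{array}{llll}
\text{(BS)}& a_0<a<a_1,& z_f<0,& \alpha=1;\\[2mm]
\text{(B)}& a_1<a<a_2,& 0<z_f<z_2,\quad& \alpha=\dfrac{c+\sqrt{2\mu(z_f)}}{c-\sqrt{2\mu(z_f)}}\in(1,2);\\[4mm]
\text{(K)}& a>a_2,& z_f>z_2,& \alpha=2 .
\end{array}
\]
The time scale $T$ and the delay $d$ are
\begin{equation}\label{def T}
T=\frac{3}{\Gamma(\alpha+2)\,\beta\int Fu^2},\qquad
d=\begin{cases}\displaystyle\frac{|\mu'(z_f)|}{c}\int_{z^*}^{z_f}\frac{dz}{\sqrt{2(\mu(z)-\mu(z_f))}}&\text{in (BS)},\\[2mm]0&\text{in (B) and (K)}.\end{cases}
\end{equation}

Let $\Lambda_\alpha$ be the Beta$(2-\alpha,\alpha)$ distribution for $\alpha<2$, and let $\Lambda_2=\delta_0$. In the $\Lambda_\alpha$-coalescent $(\Pi_s)_{s\geq0}$, any given $k$ blocks out of $n$ merge at rate $\int p^{k-2}(1-p)^{n-k}\Lambda_\alpha(dp)$. It is the Bolthausen--Sznitman coalescent for $\alpha=1$ and Kingman's coalescent for $\alpha=2$.

\begin{thm}[Phase diagram of the genealogy]\label{main}
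Assume \eqref{regime}, with $a>a_0$ and $a\notin\{a_1,a_2\}$. Let $X_0$ be a Poisson point process with intensity $F$. If $a>a_1$, the intensity may also be $F^\infty$.
\begin{enumerate}
\item For every $t>0$,
\[
\sup_{s\leq tT}\Big|\frac{N_s}N-\Big(\beta-\frac{c^2}2-\mu(z_0)\Big)\Big|\longrightarrow0\quad\text{in probability.}
\]
\item Fix $t>d$ and $n\geq1$, and sample $n$ individuals uniformly at time $tT$. Let $\Pi^\sigma_s$ be the partition of the sample according to the ancestors alive at time $(t-s)T$. Then the finite dimensional distributions of $(\Pi^\sigma_s)_{0\leq s<t}$ converge to those of $(\Pi_{(s-d)_+})_{0\leq s<t}$, where $\Pi$ is the $\Lambda_\alpha$-coalescent started from $n$ singletons.
\end{enumerate}
\end{thm}

Thus, with small mutations, the Kingman conjecture holds for $a>a_2$ and fails in (B) and (BS). In (B), the population starts from the deterministic equilibrium and keeps the size that it predicts. Nevertheless many lineages merge at once, although all births are binary. In (BS), the term $\mu(z_0)$ is the loss load predicted in \cite{HFOC}. The delay $dT$ is the time that a lineage needs to travel from the bulk to the front.

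The time scale changes even more than the shape of the tree.

\begin{prop}[Coalescence time]\label{prop T}
In (BS), $T\sim c/(\sigma|\mu'(z_f)|)$, which is of order $\log N$. In (B) and (K),
\[
\sigma\log T\longrightarrow2\int_0^{z_f\wedge z_2}\sqrt{2\mu(z)}\,dz+(a-a_2)_+ .
\]
\end{prop}

\subsubsection*{Quadratic selection}
For $\mu(z)=z^2/2$ we find $a_1=c^2/2$ and $a_2=7c^2/9$. As the environment changes faster, with $c^2<2\beta$ and $a>a_0$, the population goes through the following phases.
\[
\begin{array}{l|l|l}
\text{speed}&\text{genealogy}&\text{time scale }T\\ \hline
\rule{0pt}{13pt}c^2<9a/7&\text{Kingman}&N^{1-2c^2/(3a)+o(1)}\\[1mm]
9a/7<c^2<2a&\text{Beta, }\alpha=\sqrt{2/(1-a/c^2)}-1&N^{(c-\sqrt{2c^2-2a})^2/a+o(1)}\\[1mm]
c^2>2a&\text{Bolthausen--Sznitman}&(1+o(1))\,c\log N/(a|z_f|)
\end{array}
\]
In the last phase, $d=(|z_f|/c)\operatorname{arcsinh}(c/|z_f|)$. The threshold $a_1$ agrees with \cite[Equation (4)]{HFOC}.

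\subsection{Related works}
A single lineage is described in \cite{FGP}. Its law is derived from the individual based model in \cite{CHMT}, for fixed $\sigma$ and bounded times. Under the scaling \eqref{regime}, Champagnat, M\'el\'eard, Mirrahimi and Tran \cite{CMMT} obtain population sizes and typical lineages on the logarithmic scale, through a free boundary Hamilton--Jacobi equation. That scale does not resolve coalescence. Effective population sizes of structured populations with small noise are computed in \cite{FSTT}. Genealogies of density dependent branching processes without traits are studied in \cite{AFS,GN}.

The three coalescents of Theorem \ref{main} are those predicted by Birzu, Hallatschek and Korolev \cite{BHK} for pulled, semi-pushed and fully pushed invasion fronts. For branching Brownian motions with absorption, in which particles do not interact, the corresponding genealogies are obtained in \cite{BBS,FST,ST}. Etheridge and Penington \cite{EP} prove a Kingman limit in a bistable wave. The closest phase diagram is that of Cortines and Mallein \cite{CM}. It concerns an exactly solvable model in discrete time, where each individual has infinitely many children. For populations that adapt without an optimum, a delayed Bolthausen--Sznitman coalescent was predicted in \cite{DWF,NH} and proved by Schweinsberg \cite{Sch} in a model with beneficial mutations. To our knowledge, neither the Beta phase nor the threshold $a_2$ had been identified for a moving optimum, and no multiple merger limit had been proved there.

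Several of our tools are borrowed. Tuning $u$ so that $\int Fu=1$ is an idea of Hallatschek \cite{Hal} and Good et al.\ \cite{Good}. Product martingales go back to McKean \cite{McK}. The link between Neveu's or stable branching processes and the $\Lambda_\alpha$-coalescents is due to Bertoin and Le Gall \cite{BLG1} and Birkner et al.\ \cite{Bir}. We use neutral fractions and the ancestral process as in \cite{FGP}.

\subsection{Coalescence: a PDE point of view}
The following heuristic explains the thresholds. The function $u$ is the reproductive value of an individual. For $0<z<z_f$, its logarithmic derivative is close to $c-\sqrt{2\mu(z)}$. The moment $\int Fu^p$ is therefore dominated by the trait at which
\[
p=\frac{c+\sqrt{2\mu(z)}}{c-\sqrt{2\mu(z)}} .
\]
For $p=1$ this is the optimum, where lineages spend their time. For $p=2$ it is $z_2$, so pairs of lineages should merge \emph{ahead} of the optimum. If $z_f<z_2$, then $u$ saturates before $z_2$ is reached. The variance then comes from individuals at the front, each of which can found a macroscopic family, and the relevant tail exponent is $\alpha$.

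The proof has two main ingredients. First, changing $\kappa$ by an amount of order $1/T$ multiplies $u$ by a constant behind the front. The relation between the two is exactly a stable branching mechanism, or Neveu's mechanism if $\alpha=1$. Second, the effect of competition is uniformly close to a weighted average of the past values of the total reproductive value. It is therefore almost constant while a large family is being founded.

Section \ref{sec eq} studies the tuned equilibrium, and Section \ref{sec stable} proves the first ingredient. The second is proved in Section \ref{sec size}, using the estimates on lineages of Section \ref{sec lin}. We identify the dynamics of neutral fractions in Section \ref{sec frac} and conclude in Section \ref{sec proof}.

\subsubsection*{Notation}
All statements are for small $\sigma$. Constants in $\lesssim$ and $\asymp$ do not depend on $\sigma$. We write $\gamma$ for a positive constant and $\pol$ for a power of $1/\sigma$; both may change from line to line. A quantity is \emph{negligible} if it is $O(\sigma^p)$ for all $p$, and \emph{exponentially small} if it is $O(e^{-\gamma/\sigma})$. We write $\pi(f)=\int f\pi$ and $\pi(>y)=\int_y^\infty\pi$. We fix a smooth nondecreasing function $\xi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$.

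\section{The tuned equilibrium: proof of Propositions \ref{prop eq} and \ref{prop T}}\label{sec eq}

\subsection{The Hamilton--Jacobi limit}
In this subsection $\kappa$ is a free parameter. Put $\ell=u'/u$ and $b=v'/v=\ell-c$. Equation \eqref{eq u} reads
\begin{equation}\label{riccati}
v''=2Vv,\qquad b'+b^2=2V,\qquad V=\mu(\sigma y)-\lambda+\kappa+\beta u .
\end{equation}
If $\bar u$ is the solution with parameter $\bar\kappa$, and $h=\bar u/u$, $\delta=\kappa-\bar\kappa$, then
\begin{equation}\label{wronskian}
(v^2h')'=2v\bar v\big(\beta(\bar u-u)-\delta\big),\qquad\text{and hence}\qquad\delta\int v\bar v=\beta\int v\bar v(\bar u-u).
\end{equation}

\begin{lem}\label{lem exist}
For $0<\kappa<\lambda_\sigma$, equation \eqref{eq u} has a unique bounded positive solution. It is at most $1-\kappa/\beta$, decays faster than any exponential, and is log-concave. It is continuous and nonincreasing in $\kappa$, and tends uniformly to $0$ as $\kappa\uparrow\lambda_\sigma$.
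\end{lem}

\begin{proof}
A small multiple of $e^{cy}v_0$ is a subsolution and $1-\kappa/\beta$ is a supersolution, so a solution exists. For any $p$, the functions $e^{-p|y|}$ and $\cosh y$ are supersolutions of the linearized equation outside a compact set. Thus bounded solutions and their derivatives decay faster than any exponential, uniformly in $\kappa$.

Let $\bar\kappa\leq\kappa$. On a maximal interval where $h<1$, the function $v^2h'$ would be strictly decreasing by \eqref{wronskian}, nonpositive at the left end, and nonnegative at the right end. So $h\geq1$. This gives uniqueness and monotonicity, and continuity follows by compactness. The limit as $\kappa\uparrow\lambda_\sigma$ vanishes because
\begin{equation}\label{lin gap}
(\lambda_\sigma-\kappa)\int vv_0=\beta\int vv_0u .
\end{equation}

Finally, \eqref{riccati} gives
\begin{equation}\label{force}
(v^2b')'=2v^2V' .
\end{equation}
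On a maximal interval where $b'>0$, we have $u''=u(b'+\ell^2)>0$, so $V'$ is increasing. By \eqref{force}, $v^2b'$ cannot vanish at both ends of this interval. Hence $\log u$ is convex on a half-line, which contradicts its decay.
\end{proof}

In particular $v$, $\pi$ and $F$ are log-concave.

\begin{lem}\label{lem HJ}
Let $\sigma\to0$ and $\kappa\to\lambda-\mu(z_0)>0$, with $z_0\leq0$. Put $r(z)=c^2/2+\mu(z_0)-\mu(z)$. Along a subsequence, there is $z_f\leq z_3$ with $z_f\wedge0=z_0$ for which the following holds. On $\Omega=\{z>z_f:r(z)>0\}$,
\[
\ell(z/\sigma)\to\ell_0(z):=0,\qquad\beta u(z/\sigma)\to r(z),
\]
and outside $\overline\Omega$,
\[
\ell(z/\sigma)\to\ell_0(z):=c-\operatorname{sign}(z-z_0)\sqrt{2(\mu(z)-\mu(z_0))},
\]
both locally uniformly. Moreover $\sigma\log m\to\fa(z_f)$ if $z_f<z_3$, and $\liminf\sigma\log m\geq\fa(z_3)$ otherwise.
\end{lem}

\begin{proof}
When $\sigma y$ stays bounded, so does $V$. Hence $b$ and $b'$ stay bounded too, since a large solution of the Riccati equation blows up within unit distance. By monotonicity, $\ell(\cdot/\sigma)$ converges along a subsequence to a nonincreasing function $\ell_0$. Let $z$ be a continuity point of $\ell_0$ and let $\sigma y\to z$. Integrating \eqref{riccati} over $[y,y+1]$ gives
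\[
r(z)-\beta\int_y^{y+1}u\longrightarrow\tfrac12\ell_0(z)\big(2c-\ell_0(z)\big).
\]
If $\ell_0(z)=0$, this says that $\beta u(y)\to r(z)$. If $\ell_0(z)\neq0$, then $u(y)\to0$ because $u\leq1$, and so $(\ell_0-c)^2=2(\mu-\mu(z_0))$ at $z$.

For $z<z_0$, the function $v$ is convex on $(-\infty,z/\sigma]$, so $\ell_0(z)\geq c$. If $z_0<0$, the second alternative is impossible on $(z_0,0]$, so $\ell_0=0$ there. If $z_0=0$, then $\ell_0(0-)=c$, so $\ell_0\in\{0,c-\sqrt{2\mu}\}$ on $(0,\infty)$. In both cases monotonicity forces the stated form.

Thus $F/m$ and $\pi$ concentrate exponentially near $z^*/\sigma$ and $z_0/\sigma$ respectively. Since $m=\int e^{-2cy}u\big/\int e^{-2cy}u^2$, Laplace's method gives
\begin{equation}\label{mu large}
\sigma\log\big(m\,u(z_0/\sigma)\big)\longrightarrow\int_{z^*}^{z_0}(2c-\ell_0)>0 .
\end{equation}
Finally $-\sigma\log u(z_0/\sigma)\geq\int_{z_0}^{z_f}\ell_0+o(1)$, with equality if $\Omega\neq\emptyset$.
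\end{proof}

\begin{proof}[Proof of Proposition \ref{prop eq}]
Monotonicity of $\fa$ is clear on $[0,z_3]$. For $x<0$, change variables to $w=\mu(z)-\mu(x)\in[0,c^2/2]$. The Jacobian $1/|\mu'(z)|$ increases with $x$ by strict convexity. Continuity is clear from \eqref{def a}.

Choose $x\in(z_{\min},0)$ with $\fa(x)<a$. For $\kappa=\lambda-\mu(x)$, Lemma \ref{lem HJ} gives $m<\kappa N$. On the other hand, $m\geq1/\max u\to\infty$ as $\kappa\uparrow\lambda_\sigma$. So the largest root exists and stays away from $0$. For this root $\sigma\log m\to a$, which identifies $z_f$ along every subsequence.
\end{proof}

\subsection{The front}
From now on $\kappa$ is tuned. Let $y_0$ be the median of $\pi$, and set
\[
D_+(y)=\pi(>y)/\pi(y),\qquad D_-(y)=\pi(<y)/\pi(y).
\]
A log-concave density composed with its quantile function is concave. It follows that $\pi(y_0)\geq\frac12\max\pi$, that $D_+$ is nonincreasing, and that $D_-$ is nondecreasing. By Lemma \ref{lem HJ}, $\sigma y_0\to z_0$ and $\pi(y_0)\gtrsim\sigma$.

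In (BS) and (B), let $y_f$ be the first point where $\beta u=r(z_f)/2$. Then $\sigma y_f\to z_f$. Put
\[
\theta=\ell_0(z_f-)=\frac{2c}{\alpha+1}>\frac{2c}3,\qquad [y]=1+|y-y_f|,\qquad W=\sigma^{-1/3}.
\]
The next lemma uses only the conclusion of Lemma \ref{lem HJ}, and not the exact value of $\kappa$.

\begin{lem}\label{lem front}
In (BS) and (B), $u(y_f+\cdot)$ converges in $\mathcal C^1_{\rm loc}$ to the increasing solution of
\begin{equation}\label{wave}
\tfrac12U''-cU'+r(z_f)U=\beta U^2,\qquad U(-\infty)=0,\quad 2U(0)=U(+\infty)=r(z_f)/\beta,
\end{equation}
and $U'/U\to\theta$ at $-\infty$. Moreover
\begin{gather}
\pi(u[\cdot]^4)\asymp\pi(u)\asymp\pi(y_f)\asymp1/T,\label{front mass}\\
\pi(y)\gtrsim[y]^2\pi(y_f)\ \text{ on }[y_0,y_f],\qquad D_+(y)\lesssim1+(y_f-y)_+\ \text{ on }[y_0,\infty).\label{repulsion}
\end{gather}
In (BS) we also have $y_f-y_0\asymp W$, $\pi(y_0)\asymp1/W$ and $\int v^2\asymp W^3v(y_f)^2$. In that case $\pi$ is uniformly negligible on $(-\infty,y_0-\sigma^{-1/2}]$, and
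\begin{equation}\label{D minus}
D_-(y)\lesssim\big(W^{-2}+\sigma(y_0-y)\big)^{-1/2},\qquad y\leq y_0 .
\end{equation}
\end{lem}

\begin{proof}
Any local limit solves the equation and takes the prescribed value at $0$. It is nondecreasing because $\ell_0=0$ on $\Omega$. It is therefore the Fisher--KPP front \eqref{wave}, which is unique \cite{KPP}. The limit of $U'/U$ at $-\infty$ is at most $\theta$ and is a root of $x^2/2-cx+r(z_f)$. These roots are $\theta$ and $\alpha\theta$, so the limit is $\theta$. Also $U'(0)/U(0)<\theta\leq c$, since $U$ is not an exponential on a half-line.

By monotonicity of $\ell$, there is thus a constant $A_0$ such that
\begin{equation}\label{slopes}
\ell\geq\tfrac{2c}3+\gamma\ \text{ on }(-\infty,y_f-A_0],\qquad\ell\leq\tfrac c3\ \text{ on }[y_f+A_0,\infty),\qquad b\leq-\gamma\ \text{ on }[y_f,\infty).
\end{equation}
The logarithmic derivative of $\pi u$ is $3\ell-2c$, so \eqref{front mass} follows. The bound on $D_+$ follows as well, since $\pi(y')\leq2\pi(y)$ for $y'\geq y\geq y_0$. In (B), the first bound of \eqref{repulsion} holds because $b\leq-\gamma$ on $[z_f/(2\sigma),\infty)$.

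Consider (BS). Let $y_-$ be the negative zero of $V_0=V-\beta u$. Then $\sigma y_-\to z_f$, and $V_0(y)\sim|\mu'(z_f)|\sigma(y_--y)$ when $y-y_-=o(1/\sigma)$. The mode of $v$ lies in $[y_-,y_f]$. Since $b'\leq0$,
\begin{equation}\label{b left}
b\geq\sqrt{2V_0}\gtrsim\sqrt{\sigma(y_--y)}\qquad\text{for }y\leq y_- .
\end{equation}
Suppose that $\Delta=y_f-y_-$ satisfies $\Delta\gg W$. Then $V\leq-\gamma\sigma\Delta$ on the middle third of $[y_-,y_f]$. By Sturm's comparison theorem, $v$ would vanish there. Hence $\Delta\lesssim W$.

Put $\tilde v(x)=v(y_f-x)/v(y_f)$. For any fixed $C$, we have $|V(y_f-x)|\lesssim W^{-2}+e^{-\gamma x}$ on $[0,CW]$. Gronwall's lemma gives $\tilde v(x)\lesssim1+x$ there. Then $\tilde v''\gtrsim-W^{-2}(1+x)$ and $\tilde v'(0)\geq\gamma$, so $\tilde v(x)\gtrsim1+x$ on $[0,\gamma W]$. With \eqref{b left}, this gives $\max\tilde v\asymp W$, $\int\tilde v^2\asymp W^3$ and $y_f-y_0\asymp W$. Since $\pi(y_0)\geq\frac12\max\pi$, unimodality extends the lower bound on $\tilde v$ to $[0,y_f-y_0]$. The remaining claims follow from \eqref{b left} and from $D_-\leq1/(2b)$ where $b>0$.
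\end{proof}

\begin{proof}[Proof of Proposition \ref{prop T}]
Note that $\int Fu^2=\pi(u)$. In (B) and (K), the maximum of $\pi u$ is near $(z_f\wedge z_2)/\sigma$. The claim follows from Lemma \ref{lem HJ} and \eqref{mu large}.

In (BS), integrating \eqref{force} gives $\beta\pi(u')=-\sigma\pi(\mu'(\sigma\cdot))\sim\sigma|\mu'(z_f)|$. An integration by parts in $\int e^{-2cy}u^2u'$ gives $\pi(u')=\frac{2c}3\pi(u)$. It remains to use \eqref{def T}.
\end{proof}

We shall also use that
\begin{equation}\label{small u}
Tu(y_0)\text{ is negligible},\qquad T/m\to0 .
\end{equation}
In (BS), the first claim holds since $u(y_0)\leq e^{-\gamma W}$. In (B) and (K), $\sigma\log(Tu(y_0))$ tends to $-\int_0^{z_f\wedge z_2}(c-3\sqrt{2\mu})<0$. The second claim then follows from \eqref{mu large}.

\subsection{The occupied region and the initial condition}
We will show that the population stays in an interval $I=(-R/\sigma,y_\dagger)$. Here $R$ is a large constant, fixed in Lemma \ref{lem exit}.

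In (BS) and (B), we take $y_\dagger=y_f+A$, where $A\to\infty$ so slowly that
\begin{equation}\label{def A}
e^{cA}\leq\sigma^{-1/2},\qquad\eta A^5\to0 .
\end{equation}
The quantity $\eta\to0$ is defined in Section \ref{sec lin} and does not depend on $A$. By unimodality, $u\gtrsim1$ on $[y_f,y_\dagger]$.

In (K), fix $z'\in(z_2,z_f)$ and $\gamma_0>0$ such that
\begin{equation}\label{def gamma}
\lim\sigma\log u(z'/\sigma)<-\gamma_0,\qquad2\gamma_0<\int_{z_2}^{z'}\big(\tfrac{4c}3-2\ell_0\big).
\end{equation}
We let $y_\dagger$ be the first point where $u=e^{-\gamma_0/\sigma}$, or $R/\sigma$ if there is none. Then $y_\dagger>z'/\sigma$.

Let $G\in\{F,F^\infty\}$ be the intensity of $X_0$.

\begin{lem}\label{lem init}
In (B) and (K), $F^\infty/F=e^{o(1/\sigma)}$ uniformly on $I$, and $F^\infty/F\to1$ uniformly on $I\cap\{y\leq\gamma/\sigma\}$. In all cases,
\[
\int_{I^c}G\to0,\qquad\frac1m\int_IG\to1,\qquad\int_IGu\to1,\qquad\int_IGu^2\lesssim\sigma .
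\]
In (BS) and (B), $\int_{y_f-1}^\infty G\lesssim\sigma$.
\end{lem}

\begin{proof}
The proofs of log-concavity and of Lemma \ref{lem HJ} apply to $v_0$, with $\beta u$ removed from $V$. They give $(v_0'/v_0)(z/\sigma)\to-\operatorname{sign}(z)\sqrt{2\mu(z)}$. So $h=v_0/v$, normalized by $h(y_0)=1$, is $e^{o(1/\sigma)}$ on $I$. By \eqref{lin gap}, $\lambda_\sigma-\kappa$ is exponentially small. Integrating
\[
(v^2h')'=2vv_0(\lambda_\sigma-\kappa-\beta u)
\]
from $-\infty$ shows that $h'$ is exponentially small on $I\cap\{y\leq\gamma/\sigma\}$, for small $\gamma$. Now $F^\infty/F$ is proportional to $h$, and both profiles have mass $(\lambda+o(1))N$, concentrated near $z^*/\sigma$. This proves the first assertion.

The other assertions follow from \eqref{front mass} and Proposition \ref{prop T}. In (K), we also use that $F(y_\dagger)$ is exponentially small. If $y_\dagger<R/\sigma$, this follows from $F(y_\dagger)=(\pi u)(y_\dagger)e^{2\gamma_0/\sigma}$ and \eqref{def gamma}.
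\end{proof}

We may therefore replace $G$ by $G\one_I$, and we do so.

\section{Link between survival probabilities and stable branching}\label{sec stable}

Define the branching mechanism
\[
\psi(s)=\frac{s^\alpha-s}{(\alpha-1)\Gamma(\alpha+1)}\quad(\alpha>1),\qquad\psi(s)=s\log s\quad(\alpha=1).
\]
Put $\omega=u$ in (B) and (K), and $\omega=u+1\wedge(y_0-\sigma^{-1/2}-y)_+$ in (BS).

\begin{prop}[Change of the death rate]\label{prop scale}
For each $s>0$ there is a parameter $\kappa_s$ such that the corresponding solution $u_s$ of \eqref{eq u} is nondecreasing in $s$ and satisfies:
\begin{enumerate}
\item $T(\kappa-\kappa_s)\to\psi(s)/s$;
\item $u_s\asymp u$ on $I$;
\item for every $\e>0$, $|u_s-su|\leq(\e+C_\e\omega)u$ on $I$.
\end{enumerate}
\end{prop}

\begin{proof}
We write $\bar u=u_s$ and use the notation of \eqref{wronskian}.

\emph{Regime (K).} Choose $\bar\kappa$ so that $h(y_0)=s$. This is possible by Lemma \ref{lem exist}: $u(y_0)\to0$, whereas the solution with a fixed parameter $\lambda-\e$ stays bounded below at $y_0$. This also shows that $\bar\kappa\to\lambda$. By \eqref{mu large} and Lemma \ref{lem HJ}, $\bar u$ has the same $z_f$ as $u$. So $h=e^{o(1/\sigma)}$ when $\sigma y$ is bounded, and $\delta$ is exponentially small.

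Integrate \eqref{wronskian} from $-\infty$ if $y\leq y_0$, and from $+\infty$ otherwise. On $I$ we get
\[
|h'(y)|\leq e^{o(1/\sigma)}\big(u(y\vee(z_2/\sigma))+|\delta|\big),
\]
which is exponentially small. Thus $h\to s$ uniformly on $I$. The integrals in \eqref{wronskian} concentrate near $0$ and $z_2/\sigma$. Therefore $\delta/(\beta\pi(u))\to s-1$, which is (1).

\emph{Regimes (BS) and (B).} Put $x=(\log s)/\theta$, and choose $\bar\kappa$ so that $\bar u(y_f-x)=u(y_f)$. This is possible with $\bar\kappa\geq\kappa-o(1)$, since the solution with parameter $\kappa-\e$ tends to $(r(z_f)+\e)/\beta$ near $y_f$. Apply Lemma \ref{lem HJ} to $\bar u$. Its front cannot be to the right of $z_f$, since $\bar u(y_f-x)$ does not tend to $0$. In (BS) this forces $\bar\kappa-\kappa\to0$, which is automatic in (B). Its front cannot be to the left of $z_f$ either, since $\beta\bar u(y_f-x)$ does not tend to $r(z_f)$. Hence Lemma \ref{lem front} and \eqref{slopes} apply to $\bar u$, and
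\[
\bar u(y_f+\cdot)\to U_x:=U(\cdot+x).
\]

By \eqref{wronskian} and \eqref{slopes}, $|v^2h'|\leq4\beta\int v\bar v|\bar u-u|\lesssim v(y_f)^2$. With \eqref{repulsion}, this gives $|h'|\lesssim[y]^{-2}$ on $[y_0,y_f]$. Moreover $U_x/U\to s$ at $-\infty$. So for each $\e$ there is $A_\e$ such that $|h-s|\leq\e$ on $[y_0,y_f-A_\e]$. On $[y_f-A_\e,y_\dagger]$, both $u$ and $\bar u$ are of order one. This proves (2) and (3) to the right of $y_0$. It also gives $\int v\bar v\gtrsim\int v^2$, and hence $|\delta|\lesssim1/T$.

For $y\leq y_0$, we use \eqref{wronskian}, \eqref{small u} and the Cauchy--Schwarz inequality:
\[
|(\log h)'(y)|\lesssim\frac1{T\,v\bar v(y)}\int_{-\infty}^yv\bar v\leq\frac{\sqrt{D_-(y)\bar D_-(y)}}T .
\]
In (B) this is exponentially small. In (BS), $\bar D_-$ also satisfies \eqref{D minus}, because $\bar v(y_0)\asymp v(y_0)$ and $\int\bar v^2\asymp\int v^2$. Thus $|\log(h(y)/h(y_0))|\lesssim\sqrt{\sigma(y_0-y)}$. This completes (2) and (3), and shows that $\int v\bar v\sim s\int v^2$.

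It remains to compute $\delta$. Put $H(x)=\int e^{-2cy}U^2U_x\,dy$. By \eqref{wronskian}, \eqref{slopes} and dominated convergence,
\[
\frac\delta{\beta\pi(u)}\longrightarrow\frac{\mathcal I(x)}{sH(0)},\qquad\mathcal I(x)=\int e^{-2cy}UU_x(U_x-U)\,dy=e^{2cx}H(-x)-H(x).
\]
The operator $\mathcal D=\frac12\partial_x^2-c\partial_x+r(z_f)$ commutes with the involution $H(x)\mapsto e^{2cx}H(-x)$. By \eqref{wave}, $\mathcal DH=\beta\int e^{-2cy}U^2U_x^2$, and this function is invariant under the involution. Hence $\mathcal D\mathcal I=0$. Moreover $\mathcal I(0)=0$ and $\mathcal I'(0)=\int e^{-2cy}U^2U'=\frac{2c}3H(0)$. The characteristic roots are $\theta$ and $\alpha\theta$, so
\[
\frac{\mathcal I(x)}{H(0)}=\frac{2c}3\,\frac{e^{\alpha\theta x}-e^{\theta x}}{(\alpha-1)\theta}=\frac{\Gamma(\alpha+2)}3\,\psi(s).
\]
When $\alpha=1$, the middle expression is $\frac{2c}3xe^{cx}$. This proves (1).
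\end{proof}

\section{Long time behavior of lineages}\label{sec lin}

The ancestral process of the profile $F$ is the diffusion $Y$ with generator
\[
\cA=\tfrac12\partial_y^2+(c+F'/F)\partial_y=\tfrac12\partial_y^2+b\,\partial_y .
\]
It is reversible with respect to $\pi$, and
\begin{equation}\label{conj}
(\cL-\kappa)(uf)=u\,\cA f+\beta u^2f .
\end{equation}
The trait of a uniformly sampled individual has density $1/(mu)$ with respect to $\pi$. We use a truncated version of this density:
\[
f_0(y)=\int_y^\infty\xi(x+R/\sigma)\big(1-\xi(x-y_0)\big)\frac{\ell(x)}{m\,u(x)}\,dx,\qquad f_t=e^{t\cA}f_0,\qquad f_\infty=\pi(f_0).
\]
Then $f_0\leq1/(mu)$. By \eqref{mu large} and Lemma \ref{lem HJ}, there is $z_4>z_3$ such that $mu$ is exponentially large on $I\cap[y_0-1,z_4/\sigma]$. Hence
\begin{equation}\label{count}
|1/m-uf_0|\leq o(1)\,u\quad\text{on }I\cap\{y\leq z_4/\sigma\},\qquad1\geq f_\infty\to1 .
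\end{equation}

Let $y_1=y_f$ in (BS) and (B), and $y_1=y_0$ in (K). Define
\[
\varrho(t)=\frac{\pi(f_t\one_{>y_1})}{\pi(>y_1)},\qquad K(dt)=\frac{\varrho'(t)}{f_\infty}dt,\qquad g_t=u\big(f_t-\varrho(t)\big),\qquad\hat g_t=|g_t|+|g_t'| .
\]
Note that $\varrho(0)=0$ and $\varrho(\infty)=f_\infty$. Finally, put $\eta=2\sup\pi|f_0'|$. We have $\eta\lesssim\max F/m\to0$, because the slope of $\log F$ tends to $0$ within any bounded distance of its mode.

\begin{lem}\label{lem kernel}
The measure $K$ is a probability measure with density at most $\eta$. Moreover, on $I$:
\begin{enumerate}
\item for $y\leq y_0$, $\ \sup_t\hat g_t\leq\pol u(y_0)$ and $\int_0^\infty\hat g_t\,dt\leq\pol/F$;
\item for $y\geq y_0$ in (BS) and (B), $\ \sup_t\hat g_t\lesssim\eta u[y]^2$ and $\int_0^\infty\hat g_t\,dt\lesssim u[y]^2$;
\item for $y\geq y_0$ in (K), $\ \hat g_t\leq q(t)u$, where $\sup q+\int_0^\infty q\leq\pol$.
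\end{enumerate}
\end{lem}

\begin{proof}
The flux $J_t=-\pi f_t'$ solves $\partial_tJ=\frac12J''-bJ'$, and $\partial_t\pi(f_t\one_{>y})=J_t(y)/2$. Since $b$ is nonincreasing, $\|f_t'\|_\infty\leq\|f_0'\|_\infty$. So $J$ vanishes at infinity and the maximum principle applies. The function $\pi(>y)$ is a stationary solution, and $0\leq J_0\leq\eta\pi(>y)$. Therefore $0\leq J_t\leq\eta\pi(>y)$ for all $t$. This proves the claim on $K$, and gives
\begin{equation}\label{grad}
0\leq-f_t'\leq\eta D_+,\qquad\int_0^\infty|f_t'|\,dt\leq2D_+ .
\end{equation}
Since $f_t(y)-\varrho(t)$ is the average of $f_t(y)-f_t(y')$ over $y'>y_1$, (2) follows from \eqref{repulsion} and \eqref{slopes}.

In (K), $D_+\leq\pol$ on $[y_0-1,\infty)$. By monotonicity, the maximum of $|f_t-\varrho(t)|$ on $[y_0,y_\dagger]$ is attained at an endpoint. The function $f_t'$ solves a parabolic equation with bounded coefficients near $I$. So the interior estimate gives $|f_t'(y)|\lesssim\int_{t-1}^t\int_{y_0-1}^{y_\dagger+1}|f'|$ for $t\geq1$. With \eqref{grad}, this proves (3).

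The integral bound in (1) follows from \eqref{grad}, since $\pi(y')\geq\pi(y)/2$ for $y\leq y'\leq y_0$. For the uniform bound, let $y^*$ be the mode of $F$. On $(-\infty,y^*]$ we have $b\geq c$, and so
\[
\tfrac12F''-bF'=\tfrac12(b'-b^2+c^2)F\leq0 .
\]
Thus $F(y\wedge y^*)$ is a supersolution, and $J_t\lesssim F(y\wedge y^*)/m$. It follows that $u|f_t'|=J_t/F\lesssim1/F(y_0)\leq\pol u(y_0)$ for $y\leq y_0$. We conclude by integrating, as $u$ is increasing there.
\end{proof}

\begin{lem}[Delay]\label{lem delay}
For every $\e>0$, $K\big([(d-\e)T,(d+\e)T]\big)\to1$.
\end{lem}

\begin{proof}
Let $H_0$ be the hitting time of $y_0$ by $Y$. Its mean is $2\int_y^{y_0}D_-$ from $y<y_0$, and $2\int_{y_0}^yD_+$ from $y>y_0$.

We first bound the mixing time from $y_0$. Between its quantiles of order $\e'$ and $1-\e'$, we have $\pi\geq2\e'\pi(y_0)$. So $Y$ visits both quantiles within mean time $C_{\e'}\pi(y_0)^{-2}=o(T)$. By then it has met an independent stationary copy, with probability at least $1-2\e'$. Hence, for any initial law, the law of $Y_{t+\e T}$ is within $\PP(H_0>t)+o(1)$ of $\pi$ in total variation.

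Start $Y$ from $f_0\pi/f_\infty$, so that $Y_t$ has law $f_t\pi/f_\infty$. Then $H_0/T\to d$ in probability. In (B) and (K), this is because $\EE H_0\leq\pol$. In (BS), $\sigma Y_{t/\sigma}$ converges to the solution of $\dot z=\sqrt{2(\mu(z)-\mu(z_f))}$ started from $z^*$, until that solution reaches $z_f-\e'$. By \eqref{D minus}, the remaining time has mean $O(\sqrt{\e'}/\sigma)$. The claim follows from Proposition \ref{prop T}.

Since $f_t$ is nonincreasing, $\varrho(t)\leq2\PP(Y_t>y_0)$. This tends to $0$ for $t=(d-\e)T>0$. For $t=(d+2\e)T$, we have $\pi(|f_t-1|)\to0$. Now start $Y$ from $\pi(\cdot\mid y>y_1)$. Then $\EE H_0=o(T)$, so
\[
\varrho(t+2\e T)=\EE f_t(Y_{2\e T})\geq\pi(f_t\wedge1)-o(1)\longrightarrow1 .\qedhere
\]
\end{proof}

\section{Link between population size and reproductive value}\label{sec size}

Competition acts equally on all individuals, so a scalar weight removes it from first moments. Set
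\[
E_t=\exp\int_0^t\Big(\frac{N_s}N-\kappa\Big)ds,\qquad\tX_t=E_tX_t,\qquad Z_t=\la\tX_t,u\ra .
\]
For a test function $g$, It\^o's formula gives
\begin{equation}\label{ito}
\begin{aligned}
d\la\tX_t,g\ra&=\la\tX_t,(\partial_t+\cL-\kappa)g\ra\,dt+d\mathcal M^g_t,\\
d\la\mathcal M^g\ra_t&=E_t\big\la\tX_t,(g')^2+(\beta+\mu(\sigma\cdot)+N_t/N)g^2\big\ra\,dt,
\end{aligned}
\end{equation}
where $\mathcal M^g$ is a local martingale. Since $m=\kappa N$, we also have
\begin{equation}\label{ode E}
E_t'=\kappa\big(\la\tX_t,1\ra/m-E_t\big),\qquad E_0=1 .
\end{equation}

We say that a time $t$ is \emph{calm} if
\[
\la\tX_t,u\omega\ra\leq\e_\sigma:=\sqrt{\eta+\sigma}.
\]
At such a time no individual carries a large share of the reproductive value. By Lemmas \ref{lem front} and \ref{lem init}, $Z_0\to1$ in probability, and time $0$ is calm with probability tending to one.

Fix $t_1>0$ and $M'>M>2$. Let $\zeta_M$ be the first calm time $t$ such that $t\geq t_1T$ or $Z_t\notin(1/M,M)$. Let $\zeta$ be the minimum of $\zeta_M$, of $(t_1+1)T$, and of the first time when one of the following holds:
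\begin{equation}\label{stops}
Z_t\geq M',\qquad E_t\notin\big(\tfrac1{2M},2M\big),\qquad N_t\geq3\beta N,\qquad X_t(I^c)>0 .
\end{equation}
Constants may now depend on $t_1$, $M$ and $M'$.

By \eqref{eq u}, $Z$ is a submartingale with drift $\beta\la\tX,u^2\ra$. A birth at most doubles it. Optional stopping therefore gives the basic estimate
\begin{equation}\label{budget}
\EE\int_0^\zeta\la\tX_t,u^2\ra\,dt\lesssim1 .
\end{equation}

\subsection{A priori estimates}
Let $L$ be the Lebesgue measure of the set of times in $[0,\zeta]$ that are not calm.

\begin{lem}\label{lem occ}
We have $\EE L\lesssim1/\e_\sigma$ and
\[
\EE\int_0^\zeta\la\tX_t,\one_{y\leq y_0}/F\ra\,dt\leq\pol T .
\]
In (BS) and (B), $\ \EE\int_0^\zeta\la\tX_t,u^2[y]^4\one_{y\geq y_0}\ra\,dt\lesssim A^5$.
\end{lem}

\begin{proof}
Given $f\geq0$, define $\chi$ by $\chi'(y)=\frac2{\pi(y)}\int_y^\infty(f-\pi(f))\pi$ and $\inf_I\chi=0$. Then $\cA\chi=\pi(f)-f$. By \eqref{conj} and \eqref{ito},
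\begin{equation}\label{green}
\EE\int_0^\zeta\la\tX_t,uf\ra\,dt\leq CT\pi(f)+\int_IGu\chi+\beta\,\EE\int_0^\zeta\la\tX_t,u^2\chi\ra\,dt .
\end{equation}

Take first $f=u[y]^4\one_{y\geq y_0}$, so that $\pi(f)\lesssim1/T$. By Lemma \ref{lem front}, $|\chi'|$ is at most a constant times $D_-/T$ to the left of $y_0$, $[y]^{-2}$ on $[y_0,y_f]$, and $[y]^4$ to the right of $y_f$. Also $\int_{-R/\sigma}^{y_0}D_-\lesssim T$. Hence $\chi\lesssim A^5$ on $I$, and \eqref{budget} gives the last claim.

Take next $f=\one_{[-R/\sigma,y_0]}/\pi$, so that $\pi(f)\leq\pol$. To the right of $y_0$, $|\chi'|\leq\pol$. To the left, $-\pol/\pi\leq\chi'\leq2\pi(f)D_-\leq\pol$. Hence $\chi\leq\pol(1+f)$ on $I$, and $u^2\chi\leq\pol u^2+\pol u(y_0)\,uf$. As $u(y_0)$ is negligible, the second term is absorbed by the left side of \eqref{green}. This gives the second claim.

In (BS), $u(\omega-u)$ is at most a negligible multiple of $\one_{y\leq y_0}/F$. So in all regimes $\EE\int_0^\zeta\la\tX,u\omega\ra\,dt\lesssim1$, which bounds $\EE L$.
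\end{proof}

In particular, $\eta L\to0$ and $L/T\to0$ in mean.

\begin{lem}\label{lem exit}
If $R$ is large, then $\PP\big(N_\zeta\geq3\beta N\text{ or }X_\zeta(I^c)>0\big)\to0$.
\end{lem}

\begin{proof}
Above $2\beta N$, deaths are at least twice as frequent as births. Since $T\leq N$, the probability of reaching $3\beta N$ is $O(N^22^{-\beta N})+o(1)$.

Next, $(\cL-\kappa)\cosh\leq e^{C/\sigma}$ and $\int G\cosh\leq e^{C/\sigma}$, with $C$ independent of $R$. So $\EE\la\tX_\zeta,\cosh\ra\lesssim e^{C'/\sigma}$ for some $C'$ independent of $R$, $M$ and $M'$. If $R>C'$, the points $\pm R/\sigma$ are reached with vanishing probability.

It remains to treat $y_\dagger$. In (BS) and (B), take $w=\xi(y-y_f)e^{c(y-y_f)}$. On $[y_f,y_\dagger]$ we have $(\cL-\kappa)w=(\lambda-\kappa-\mu(\sigma y))w\lesssim W^{-2}e^{cA}\leq1$. Thus $(\cL-\kappa)w\lesssim u^2$ on $I$. By \eqref{budget}, \eqref{def A} and Lemma \ref{lem init}, $\EE\la\tX_\zeta,w\ra\lesssim1$. So $y_\dagger$ is reached with probability $O(e^{-cA})$.

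In (K), if $y_\dagger<R/\sigma$, take $w=\xi(y-z_2/\sigma)e^{4c(y-y_\dagger)/3}$. For $y\geq z_2/\sigma$,
\[
(\cL-\kappa)w=\big(\mu(z_2)-\mu(\sigma y)+o(1)\big)w .
\]
This is negative when $\sigma y\geq z_2+\gamma$. For $|\sigma y-z_2|\leq\gamma$ with $\gamma$ small, $e^{4c(y-y_\dagger)/3}/u^2$ is exponentially small by \eqref{def gamma}. Hence $(\cL-\kappa)w\leq o(1)u^2$ on $I$. Since $\ell_0\leq2c/3$ beyond $z_2$, we also have $\int_IGw\leq e^{o(1/\sigma)}(Fw)(z_2/\sigma)\to0$. So $\EE\la\tX_\zeta,w\ra\to0$, while $w(y_\dagger)=1$.
\end{proof}

\subsection{The size of neutral fractions}\label{sec labels}
Let $\tau_1<\dots<\tau_p$ be positive random times, independent of the population and known at time $0$. Assume that each has a density bounded by $C/T$. At time $\tau_l$, every individual receives an independent label, drawn from a fixed law $x^l$ on a finite set. Labels are inherited. A \emph{colour} is a sequence $j=(j_1,\dots,j_p)$ of labels.

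The neutral fraction $\tX^j_t$ is obtained from $\tX_t$ by giving each individual the weight
\[
\prod_{l:\tau_l\leq t}\one_{\{\text{its $l$-th label is }j_l\}}\prod_{l:\tau_l>t}x^l_{j_l}.
\]
Put $Z^j_t=\la\tX^j_t,u\ra$, with $Z^j_t=Z^j_0$ for $t<0$, and $K*Z^j_t=\int Z^j_{t-s}K(ds)$. The case $p=0$ is the whole population.

\begin{prop}[Response of the population size]\label{prop size}
In probability,
\[
\sup_{t\leq\zeta}\big|\la\tX^j_t,1\ra/m-K*Z^j_t\big|\to0,\qquad\sup_{t\leq\zeta}|E_t-K*Z_t|\to0 .
\]
Moreover, on $[0,\zeta]$:
\begin{enumerate}
\item $\sup_{|t-t'|\leq L}|E_t-E_{t'}|\to0$ in probability;
\item for each $\e>0$, the maximal number of disjoint intervals on which $E$ varies by $\e$ is tight;
\item if $d=0$, then $T^{-1}\int_0^\zeta|E_t-Z_t|\,dt\to0$ in probability.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: regularity.} The stopped process $Z$ is a bounded submartingale on $\{Z_0<M'\}$. By the upcrossing inequality, it is uniformly within $\e$ of a step function with a tight number of jumps. The convolution of this step function with $K$ has tight total variation. Its Lipschitz constant is at most $\eta$ times a tight variable. With $\eta L\to0$ and Lemma \ref{lem delay}, this proves (1)--(3) for $K*Z$ in place of $E$. Property (1) also holds with $L$ replaced by any constant. By \eqref{ode E}, it is therefore enough to prove the first convergence. We begin with the whole population.

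Put $\Delta_t=\la\tX_t,1\ra/m-K*Z_t$. The process $\la\tX_t,1\ra/m$ has bounded drift, and its martingale part has total bracket $O(T/m)=o(1)$. So $|\Delta_t-\Delta_{t'}|\leq C|t-t'|+o(1)$ in probability, uniformly over $|t-t'|\leq1$. Also $\Delta_0\to0$. Hence it suffices to prove that, for every $\e>0$,
\begin{equation}\label{in measure}
\operatorname{Leb}\{t\leq\zeta:|\Delta_t|>\e\}\to0\quad\text{in probability}.
\end{equation}

\emph{Step 2: a Duhamel formula.} By \eqref{count}, we may replace $1/m$ by $g_0=uf_0$ for $y\leq z_4/\sigma$. Larger traits belong to $I$ only in (K). There, $w=\xi(y-z_4/\sigma)$ satisfies $(\cL-\kappa)w\leq-\gamma w+o(1)mu$. Since $\mathcal M^w/m$ has total bracket $O(T/m)$, we get $\sup_{t\leq\zeta}\la\tX_t,w\ra/m\to0$. So these traits can be ignored.

Apply \eqref{ito} to $s\mapsto g_{t-s}$. By \eqref{conj}, for $t\leq\zeta$,
\begin{equation}\label{duhamel}
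\la\tX_t,g_0\ra=\int_0^t\varrho'(s)Z_{t-s}\,ds+\la X_0,g_t\ra+S_t+\mathcal N_t .
\end{equation}
Here $S_t=\beta\int_0^{t\wedge\zeta}\la\tX_s,ug_{t-s}\ra ds$, and $\mathcal N_t$ is the value at time $t\wedge\zeta$ of a martingale with bracket at most $C\int_0^{t\wedge\zeta}\la\tX_s,\hat g_{t-s}^2\ra ds$.

We have $f_t\leq2$ on $[y_0,\infty)$, and $\pi(f_t\one_{<-R/\sigma})$ is nonincreasing in $t$. So Lemma \ref{lem init} gives $\EE\la X_0,g_t\ra=f_\infty-\varrho(t)+o(1)$, uniformly in $t$. This mean and the first term of \eqref{duhamel} add up to $K*Z_t+o(1)$. By Lemmas \ref{lem init} and \ref{lem kernel},
\[
\int_0^\infty\operatorname{Var}\la X_0,g_t\ra\,dt=\int_IG\int_0^\infty g_t^2\,dt\longrightarrow0 .
\]

\emph{Step 3: the error terms.} Split $S=S^-+S^+$ and $\mathcal N=\mathcal N^-+\mathcal N^+$, according to whether the individual concerned is to the left or to the right of $y_0$. By Lemmas \ref{lem kernel} and \ref{lem occ} and by \eqref{small u},
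\[
\EE\int_0^\infty\big(|S^-_t|+|\mathcal N^-_t|^2\big)dt\leq\pol u(y_0)\,\EE\int_0^\zeta\la\tX_s,\one_{y\leq y_0}/F\ra\,ds\leq\pol u(y_0)T\to0 .
\]
In (BS) and (B), the same lemmas give
\[
\EE\sup_t|S^+_t|+\EE\int_0^\infty|\mathcal N^+_t|^2dt\lesssim\eta A^5\to0 .
\]
In (K), $u\leq e^{-\gamma_0/\sigma}$ on $I$. So $|S^+_t|$, and the jumps and the bracket of the martingale defining $\mathcal N^+_t$, are all at most $\pol e^{-\gamma_0/\sigma}$. By \eqref{budget}, $\int_0^\infty\EE|\mathcal N^+_t|^2dt\leq\pol$. The Burkholder--Rosenthal inequality then yields $\int_0^\infty\EE|\mathcal N^+_t|^4dt\leq\pol e^{-\gamma_0/\sigma}$. This proves \eqref{in measure}.

\emph{Step 4: fractions.} The same proof applies to $\tX^j\leq\tX$, with an additional centred jump at each $\tau_l$. Its contribution to $\la\tX^j,1\ra/m$ has variance $O(1/m)$. Its contribution to \eqref{duhamel} has conditional variance at most $C\la\tX_{\tau_l},g^2_{t-\tau_l}\ra$. Integrating in $t$ and averaging over $\tau_l$ gives at most
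\[
\frac CT\,\EE\int_0^\zeta\Big\la\tX_s,\int_0^\infty g_t^2\,dt\Big\ra ds,
\]
which tends to $0$ by the bounds of Step 3.
\end{proof}

\section{Dynamics of neutral fractions}\label{sec frac}

\subsection{A martingale problem}
For $\alpha<2$, let $\nu(dw)=w^{-1-\alpha}dw/(\Gamma(\alpha)\Gamma(2-\alpha))$. Comparing second derivatives shows that, for some constant $b_\alpha$,
\[
\psi(s)=b_\alpha s+\int_0^\infty\Big(e^{-sw}-1+\frac{sw}{1+w}\Big)\nu(dw).
\]
For $E>0$ and $x\in[0,\infty)^q$, with canonical basis $(\mathbf e_j)$, define
\[
\cG_Ef(x)=\sum_j\frac{x_j}E\Big(\int\Big(f(x+Ew\mathbf e_j)-f(x)-\frac{Ew}{1+w}\partial_jf(x)\Big)\nu(dw)-b_\alpha E\,\partial_jf(x)\Big).
\]
For $\alpha=2$, define $\cG_Ef=\frac12\sum_jx_j(E\partial_j^2f+\partial_jf)$. In all cases,
\begin{equation}\label{G exp}
\cG_Ee^{-s\cdot x}=e^{-s\cdot x}\sum_jx_j\frac{\psi(s_jE)}E .
\end{equation}
Write $|x|=\sum_jx_j$. When $\alpha=1$,
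\begin{equation}\label{G one}
\cG_E=\cG_{|x|}-\log(E/|x|)\sum_jx_j\partial_j .
\end{equation}

In this section, the individuals alive at a deterministic time $\tau$ are divided in any way into $q$ heritable colours. We write $\bZ=(Z^1,\dots,Z^q)$ for the corresponding parts of $Z$. A stopping time $\rho\in[\tau\wedge\zeta,\zeta]$ is \emph{admissible} if it is almost surely either calm or equal to $\zeta$. Increments between admissible times are zero when $\zeta<\tau$.

\begin{prop}\label{prop mart}
We have $\lim_{M'\to\infty}\limsup_{\sigma\to0}\PP(\zeta<\zeta_M)=0$. For $f\in\mathcal C_c^\infty([0,\infty)^q)$,
\begin{equation}\label{mart}
\EE\Big[f(\bZ_{\rho_2})-f(\bZ_{\rho_1})-\frac1T\int_{\rho_1}^{\rho_2}\cG_{E_t}f(\bZ_t)\,dt\Big]\longrightarrow0
\end{equation}
as $\sigma\to0$ and then $M'\to\infty$, uniformly over $\tau$, the colouring, and admissible times $\rho_1\leq\rho_2$.
\end{prop}

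\begin{proof}
\emph{Step 1: a product functional.} Fix $s\in(0,\infty)^q$ and a small $\e>0$. We follow $E$ with a piecewise constant process $\bar E$, with values in the finite set $e^{\e\mathbb Z}\cap[\frac1{4M},4M]$. At time $\rho_1$, choose $\bar E$ with $|\log(E/\bar E)|\leq\e/2$. Choose it again in this way at each calm time when $|\log(E/\bar E)|\geq\e$. Put $p_t=E_t/\bar E_t$.

By Proposition \ref{prop size}(1) and (2), the number of updates is tight, and $|\log p_t|<2\e$ throughout with probability tending to one. So we may stop when $|\log p_t|$ reaches $2\e$ or after $n_\e$ updates, where $n_\e$ is a constant. This changes the time interval only on an event of probability at most $\e+o(1)$.

For an individual $i$ of colour $j$, put $\phi_i=p_t\,u_{s_j\bar E_t}(y_i)$. We have $\phi_i\leq1$ for small $\e$, by Lemma \ref{lem exist}. By Proposition \ref{prop scale}(2) and monotonicity,
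\begin{equation}\label{phi}
\phi_i\asymp E_tu(y_i),\quad\text{with constants depending only on $s$ and $M$.}
\end{equation}
Let $\Phi_t=\prod_i(1-\phi_i)$. A birth from $i$ replaces the factor $1-\phi_i$ by its square, and a death removes it. We have $p_t'=(N_t/N-\kappa)p_t$, so the competition term cancels. By \eqref{eq u}, the drift of $\Phi$ between updates is exactly
\begin{equation}\label{drift}
\sum_i\Big((\kappa-\kappa_{s_j\bar E_t})\phi_i+\beta(1-p_t^{-1})\phi_i^2\Big)\prod_{i'\neq i}(1-\phi_{i'}),
\end{equation}
where $j$ is the colour of $i$.

By \eqref{budget} and \eqref{phi}, the quadratic terms contribute $O(\e)$ in expectation. The linear terms are $O(1/T)$, so times that are not calm contribute $o(1)$ to them. At calm times, Proposition \ref{prop scale}(3) gives
\[
\sum_{i\text{ of colour }j}\phi_i=s_jZ^j_t+o(1),\qquad\sum_i\phi_i^2=o(1),\qquad\Phi_t=e^{-s\cdot\bZ_t}+o(1).
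\]
Each update therefore changes $\Phi$ by $o(1)$. By Proposition \ref{prop scale}(1) and \eqref{G exp}, the linear terms at calm times add up to $T^{-1}(\cG_{E_t}e^{-s\cdot x}(\bZ_t)+O(\e)+o(1))$. We obtain
\begin{equation}\label{mart phi}
\Big|\EE\Big[\Phi_{\rho_2}-\Phi_{\rho_1}-\frac1T\int_{\rho_1}^{\rho_2}\cG_{E_t}e^{-s\cdot x}(\bZ_t)\,dt\Big]\Big|\leq C\e+o(1),
\end{equation}
where $C$ does not depend on $\e$, and $\Phi$ is frozen at the additional stopping time.

\emph{Step 2: the event $\zeta<\zeta_M$.} The last two conditions of \eqref{stops} are handled by Lemma \ref{lem exit}. Reaching $(t_1+1)T$ requires $L\geq T$. At calm times before $\zeta$, we have $Z\in(1/M,M)$, and the other times have weight at most $\eta L$ in $K*Z$. So, by Proposition \ref{prop size}, $E$ leaves $(\frac1{2M},2M)$ with vanishing probability.

For the first condition, use \eqref{mart phi} with $q=1$, $\rho_1=0$ and $\rho_2=\zeta$. By \eqref{phi}, $\Phi\leq e^{-\gamma Z}$ with $\gamma=\gamma(s,M)$. Letting $\sigma\to0$ and then $\e\to0$, we find
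\[
(1-e^{-\gamma M'})\limsup_{\sigma\to0}\PP(Z_\zeta\geq M')\leq s+(t_1+1)M\sup_{1/(2M)\leq E\leq2M}\frac{|\psi(sE)|}E .
\]
Now let $M'\to\infty$ and then $s\to0$.

\emph{Step 3: general test functions.} By Step 2, admissible times are calm with high probability. So \eqref{mart phi} gives \eqref{mart} for $f=e^{-s\cdot x}$. Any $f\in\mathcal C_c^\infty$ can be written $e^{-|x|}g(e^{-x_1},\dots,e^{-x_q})$, with $g$ smooth on $[0,1]^q$. Approximate $g$ by polynomials in $\mathcal C^2$. This approximates $f$ by combinations of exponentials, uniformly with two derivatives, and \eqref{mart} follows.
\end{proof}

\subsection{Removing the localization}

\begin{lem}\label{lem loc}
For every $t_1$, $\ \lim_{M\to\infty}\limsup_{\sigma\to0}\PP(\zeta_M<t_1T)=0$.
\end{lem}

\begin{proof}
Take $q=1$ and $f(x)=g(\log x)$. Here $g$ is smooth, takes values in $[0,1]$, is supported in $(-\log M,\log M)$, and satisfies $g(0)=1$. Since $\int dw/(1+|w|)=\infty$, we can choose it so that
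\[
\e_M:=\sup_w\,(1+|w|)\big(|g'(w)|+|g''(w)|\big)\longrightarrow0\qquad\text{as }M\to\infty .
\]
Then $|\cG_xf(x)|\leq C\e_M$, with $C$ depending only on $\alpha$.

If $\alpha>1$, Proposition \ref{prop size}(3) allows us to replace $E_t$ by $Z_t$ in \eqref{mart}. Taking $\rho_1=0$ and $\rho_2=\zeta$ gives $\limsup\PP(\zeta_M<t_1T)\leq C(t_1+1)\e_M$.

If $\alpha=1$, we argue by induction over steps of length $d/2$. Assume the claim for $t_1-d/2$; if this number is not positive, use $Z_0\to1$ instead. Given $\e>0$, Proposition \ref{prop size} and Lemma \ref{lem delay} provide a constant $M_1$, independent of $M$ and $M'$, such that $|\log E|<M_1$ on $[0,\zeta]$ with probability at least $1-\e-o(1)$. Let $\rho_2$ be the minimum of $\zeta$ and the first calm time when $|\log E|\geq M_1$. By \eqref{G one}, $|\cG_{E_t}f|\leq(C+1+M_1)\e_M$ at calm times before $\rho_2$. Thus
\[
\limsup_{\sigma\to0}\PP(\zeta_M<t_1T)\leq\e+(t_1+1)(C+1+M_1)\e_M .
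\]
Let $M\to\infty$ and then $\e\to0$.
\end{proof}

\section{Link between fractions and genealogies: proof of Theorem \ref{main}}\label{sec proof}

Take $t_1=t+1$. In this section, limits are taken as $\sigma\to0$, then $M'\to\infty$, then $M\to\infty$. By Proposition \ref{prop mart} and Lemma \ref{lem loc}, $\PP(\zeta\geq t_1T)\to1$.

(1) We have $N_s/N=\kappa\la\tX_s,1\ra/(mE_s)$. The claim follows from Propositions \ref{prop eq} and \ref{prop size}.

(2) \emph{Frequencies.} In the setting of Section \ref{sec frac}, let $\mathbf R=\bZ/Z$, and let $Q$ be a polynomial. Apply \eqref{mart} to $f(x)=Q(x/|x|)g(|x|)$, where $g\in\mathcal C_c^\infty(0,\infty)$ takes values in $[0,1]$ and equals $1$ on $[\frac1{2M},M'']$. We may replace $E_t$ by $Z_t$. For $\alpha>1$, this is Proposition \ref{prop size}(3). For $\alpha=1$, it follows from \eqref{G one}, because $\sum_jx_j\partial_jQ(x/|x|)=0$.

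A jump of $x_j$ by $|x|w$ moves $\mathbf R$ to $\mathbf R+p(\mathbf e_j-\mathbf R)$, with $p=w/(1+w)$. The image of $\nu$ under this change of variables is $p^{-2}\Lambda_\alpha(dp)$. So, as $M''\to\infty$, $\cG_{|x|}f(x)$ converges uniformly on $1/M\leq|x|\leq M$ to
\[
\mathcal WQ(\mathbf R)=\int\sum_jR^j\Big(Q\big(\mathbf R+p(\mathbf e_j-\mathbf R)\big)-Q(\mathbf R)\Big)\frac{\Lambda_\alpha(dp)}{p^2}.
\]
For $\alpha=2$, a direct computation gives $\mathcal W=\frac12\sum_{i,j}R^i(\delta_{ij}-R^j)\partial_i\partial_j$. In both cases $\mathcal W$ is the generator of the $\Lambda_\alpha$-Wright--Fisher process, and it preserves the polynomials of degree at most $n$.

Write $s^+$ for the minimum of $\zeta$ and the first calm time at or after $s$. We have shown that, uniformly over $\tau\leq s\leq tT$,
\[
\EE Q(\mathbf R_{s^+})=\EE Q(\mathbf R_{\tau^+})+\frac1T\int_\tau^s\EE\,\mathcal WQ(\mathbf R_{(s')^+})\,ds'+o(1).
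\]
Gronwall's lemma, in the space of polynomials of degree at most $n$, gives
\begin{equation}\label{moments}
\EE Q(\mathbf R_{s^+})=\EE\big[(e^{(s-\tau)\mathcal W/T}Q)(\mathbf R_{\tau^+})\big]+o(1).
\end{equation}

\emph{Successive labels.} Let $s_1>\dots>s_p$ be independent and uniform on disjoint subintervals of $(0,t-d)$. Label the population as in Section \ref{sec labels} at the times $\tau_l=(t-d-s_l)T$. Since $\EE L/T\to0$, these times are calm with high probability. At a calm time $\la\tX,u^2\ra=o(1)$. So, by Chebyshev's inequality, the labelling splits each existing fraction in the proportions $x^l+o(1)$.

Apply \eqref{moments} between successive labellings, conditionally on $(s_l)$. At the time $\rho=((t-d)T)^+$, the moments of $\mathbf R$ converge to those of a $\Lambda_\alpha$-Wright--Fisher process whose types are split in this way.

\emph{Sampling.} By Proposition \ref{prop size}, the frequency of colour $j$ among the individuals alive at time $tT$ is $K*Z^j_{tT}/K*Z_{tT}+o(1)$. We claim that this is $R^j_\rho+o(1)$ in probability.

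In \eqref{mart}, we may replace $\rho_2$ by $\rho_1$ outside any event known at time $\rho_1$. So \eqref{mart} also holds for the conditional expectation, in $L^1$. Apply it to $f$ and $f^2$, where $f(x)=x_j$ on $|x|\leq2M$. For $\tau_p\leq s\leq s'$, this gives
\[
\EE\big(f(\bZ_{(s')^+})-f(\bZ_{s^+})\big)^2\leq C_M(s'-s)/T+o(1).
\]
By Lemma \ref{lem delay}, $K$ concentrates near $dT$. Times that are not calm have weight at most $\eta L$. The claim follows.

\emph{Duality.} We use the duality between $\Lambda$-Wright--Fisher processes and $\Lambda$-coalescents \cite{BLG2}. It states that $n$ independent draws from the frequencies at time $s$ have the same law as the types obtained by giving each block of $\Pi_s$ an independent type, drawn from the initial frequencies. Apply it between successive labellings. For any colours $j(1),\dots,j(n)$, the probability that the sample has these colours converges to
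\begin{equation}\label{colours}
\EE\prod_{l=1}^p\ \prod_{B\in\Pi_{s_l}}\ \sum_kx^l_k\,\one_{\{j_l(i)=k\text{ for all }i\in B\}} .
\end{equation}
Labels are neutral, so this probability is also given exactly by \eqref{colours} with $\Pi^\sigma_{d+s_l}$ in place of $\Pi_{s_l}$.

Use $n+1$ labels, so that $x^l_1,\dots,x^l_n$ are free variables. Both expressions are polynomials of bounded degree in these variables, so their coefficients converge. Given partitions $P_1,\dots,P_p$ of $\{1,\dots,n\}$, let $j_l(i)$ be the index of the block of $P_l$ that contains $i$. The coefficient of $\prod_l\prod_{k\leq|P_l|}x^l_k$ in \eqref{colours} is $\PP(\Pi_{s_l}=P_l\text{ for all }l)$. Hence $(\Pi^\sigma_{d+s_l})_l$ converges in law to $(\Pi_{s_l})_l$.

Finally, $\Pi^\sigma$ is monotone and $\Pi$ has no fixed discontinuity. Given finitely many deterministic times in $(d,t)$, place a random time just before and just after each of them. This gives convergence at these times. A random time just after $d$ shows that $\Pi^\sigma$ consists of singletons on $[0,d]$, with probability tending to one. This concludes the proof. \qed

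\section{Discussion}

A single ancestral lineage does not reveal the shape of the genealogy. The ancestral process settles at the optimum in both (B) and (K), and the limiting population size is the same, yet the coalescents differ. Multiple mergers appear at a lower speed of environmental change than the loss of the optimal trait. With quadratic selection, the ratio of the two speeds is $3/\sqrt{14}\approx0.80$. In this model, the shape of genealogies thus changes before the additional load sets in.

\subsection*{Beyond our model}
Theorem \ref{main} does not cover the two critical values $a_1$ and $a_2$, nor the range $a\leq a_0$, where extinction is expected. It concerns a population that starts from its equilibrium profile and is observed over any fixed multiple of the coalescence time. We do not prove convergence to that profile from other initial conditions.

We have also relied on Brownian mutations, through log-concavity and the maximum principle for the flux. For the non local mutation operator of \cite{FGP}, the stationary Hamilton--Jacobi equation again allows two slopes at each trait. We conjecture that the same three phases occur, with $\alpha$ equal to the ratio of these two slopes at the front as long as that ratio is below $2$.

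\end{document}
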